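\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Resonant Delocalization by Deterministic Long-Range Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson localization is expected to fail when each site has many resonant partners. We prove this for deterministic hopping, where the potential is the only source of randomness. On $\Z^d$, if the hopping is bounded, translation invariant and of size $|x|^{-\alpha}$ with $\alpha<d$, then the spectrum is purely continuous for every iid potential with a density, however strong. For an arbitrary bounded convolution, complete localization at all large disorders forces the kernel into $\ell^p$ for every $p>1$. This is a converse of the Aizenman--Molchanov theorem. On finite graphs we prove a local law which shows that when the hopping acts through polynomially many evenly spread channels, an eigenvector occupies about as many sites as there are channels. The partial delocalization found on the complete graph corresponds to a single channel.
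\end{abstract}

\maketitle

\section{Random Schr\"odinger operators with long-range hopping}

\subsection{The operator and its phase diagram}

We consider on $\ell^2(\Z^d)$, $d\ge1$, the operator
\begin{equation}\label{eq:H}
H=T+V,\qquad (T\psi)(x)=\sum_yT(x-y)\psi(y).
\end{equation}
The hopping $T$ is non-random, self-adjoint and bounded. Equivalently, its dispersion relation is a bounded real function. The values $V_x$ of the potential are independent, with a common probability density $\varrho$. The strength of the disorder is included in $\varrho$.

To first order, a site $y$ hybridizes with the origin when $|V_y-V_0|\lesssim|T(y)|$. The mean number of such sites is proportional to $\sum_y|T(y)|$. This count, due to Anderson \cite{An} and Levitov \cite{Le}, suggests that strong disorder localizes the spectrum if the sum converges and fails to do so if it diverges. The first half is essentially the theorem of Aizenman and Molchanov \cite{AM}, whose hypothesis is $\sum_y|T(y)|^s<\infty$ for some $s<1$.

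The difficulty with the second half is that the true tunneling amplitude is a sum over paths. For deterministic $T$ this sum may cancel the direct term. Such screening occurs on the complete graph \cite{ASW}, and numerically for the kernel $|x|^{-\alpha}$ with $\alpha<d$, which defines an unbounded operator \cite{DKSS}. We show that for bounded $T$ it does not restore localization.

Say that $T$ has \emph{decay exponent} $\alpha>d/2$ if
\begin{equation}\label{eq:alpha}
\sup_{L\ge1}L^{2\alpha-d}\sum_{|x|\ge L}|T(x)|^2<\infty,\qquad
\limsup_{L\to\infty}L^{\alpha-d}\sum_{L\le|x|\le2L}|T(x)|>0.
\end{equation}
This holds if $|T(x)|\asymp|x|^{-\alpha}$, and it puts no condition on signs or phases. Our results on the lattice are as follows.
\begin{enumerate}
\item If $\alpha<d$, then for every density $\varrho$ the operator $H$ almost surely has no eigenvalues (Theorem~\ref{thm:power}).
\item If $T$ is arbitrary and $\sum_x|T(x)|^p=\infty$ for some $p>1$, then for Anderson's uniform distribution $H$ has continuous spectrum at all large disorders (Theorem~\ref{thm:converse}).
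\end{enumerate}
Together with \cite{AM}, this places the threshold for complete localization at strong disorder at $\alpha=d$ for power laws, and at $p=1$ in general. The borderline itself is not treated.

\subsection{From one mixing channel to many}

Aizenman, Shamis and Warzel \cite{ASW} studied the complete graph on $M$ vertices, where $T$ has rank one. They found resonant bands whose eigenfunctions are delocalized in the $\ell^1$ sense, while their $\ell^2$ mass stays on a few sites. Their aim was to test a general rule: quasi-modes hybridize once the tunneling amplitude $\tau$ reaches the level spacing $\Delta$.

We treat the regime in which $\tau/\Delta$ is a positive power of $M$. If $T$ has eigenvalues $t_k$, its effective number of channels is $r=\sum_k\min\{t_k^2,1\}$. Suppose that $M^a\le r\ll M$ and that the channels are evenly spread over the sites. Then, up to factors $M^\varepsilon$, every bulk eigenvector has $\|\psi\|_\infty^2\le1/r$ and is concentrated on $r$ sites (Theorem~\ref{thm:band}). Thus many channels produce bands which are $\ell^2$-delocalized, and which occupy a vanishing fraction of the graph.

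\subsection{Relation to past works}

Resonant delocalization was established on trees by Aizenman and Warzel \cite{AW13}. In \cite{AW16} they gave a criterion on general graphs, based on the work of Simon and Wolff \cite{SW}. It assumes bounds on the typical and on the mean tunneling amplitude at real energies. Section~\ref{sec:count} uses the same single-site resonances, with a counting argument in place of their second-moment estimate. The lower bound on the amplitudes is here proved from the hopping alone. To our knowledge, previous rigorous results for slowly decaying deterministic hopping concern the localized side; see \cite{JS} for the most recent.

Non-ergodic extended states in the Rosenzweig--Porter model, where $T$ is a small Wigner matrix, were predicted in \cite{KKCA} and established in \cite{vSW,Be,CEH}. Those proofs use the independence of the entries of $T$. Correlated and low-rank hopping was studied heuristically and numerically in \cite{NKK,KK}.

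For the lattice Laplacian at weak disorder there has been much recent progress \cite{BDH,OAI,YY}. Section~\ref{sec:local} shares two devices with these works. One is the gradual replacement of an absorbing potential by the true one, and the other is the control of fourth powers along rows of the resolvent. In \cite{OAI,YY} the estimates are closed through diffusion in $d\ge3$. Here they are closed by a maximum principle which uses no geometry.

\section{Counting resonances}\label{sec:count}

\subsection{Quasi-modes and regular sites}

Write $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. For real $E$, $G(x,y;E)$ denotes the boundary value from $\C^+$. Let $H^{(y)}$ be the compression of $H$ to $\ell^2(\Z^d\setminus\{y\})$, and let $\mathbf t_y$ be the restriction of $T\delta_y$ to that set. Then
\[
G(y,y;z)=\frac1{V_y-\sigma_y(z)},\qquad
\sigma_y(z)=z-T(0)+\langle\mathbf t_y,(H^{(y)}-z)^{-1}\mathbf t_y\rangle .
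\]

We say that $y$ \emph{carries a quasi-mode} at $E\in\R$ if $H^{(y)}-E$ is injective and has $\mathbf t_y$ in its range. In that case $\sigma_y=\sigma_y(E)$ is real, and
\begin{equation}\label{eq:h}
h_y:=\delta_y-(H^{(y)}-E)^{-1}\mathbf t_y\quad\text{satisfies}\quad(H-E)h_y=(V_y-\sigma_y)\delta_y .
\end{equation}
Neither this property, nor $h_y$, nor $\sigma_y$ depends on $V_y$. Any $\ell^2$ solution of $(H-E)\psi=0$ off $y$ equals $\psi(y)h_y$. Hence, if $V_y\ne\sigma_y$, then $E$ is not an eigenvalue of $H$, and
\begin{equation}\label{eq:Gh}
G(x,y;E)=\frac{h_y(x)}{V_y-\sigma_y}.
\end{equation}

\begin{definition}
Let $K\ge1$. A real number $v$ is \emph{$K$-thick} if
\[
\PP\big(u/2\le|V_0-v|\le u\big)\ge u/K\qquad\text{for all }0<u\le1/K.
\]
A site $y$ is \emph{$K$-regular} at $E$ if it carries a quasi-mode, $\|h_y\|\le K$, $\sigma_y$ is $K$-thick, and $|V_y-\sigma_y|\ge1/K$. The random set of such energies is denoted by $\mathcal R_y^K$.
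\end{definition}

These conditions are jointly measurable in $(V,E)$, and they become weaker as $K$ grows. Every Lebesgue point at which $\varrho>0$ is $K$-thick for some $K$. The next lemma is a form of the Simon--Wolff argument \cite{SW}.

\begin{lemma}\label{lem:SW}
\begin{enumerate}
\item[(a)] If $H$ has eigenvalues with positive probability, then for some $K$ the set $\mathcal R_0^K$ has positive Lebesgue measure with positive probability.
\item[(b)] Suppose that $H$ almost surely has pure point spectrum, and that $\varrho$ is bounded below by a positive constant on an open interval $J$. Then almost surely, almost every $E$ with $\Re\sigma_0(E+i0)\in J$ lies in $\bigcup_K\mathcal R_0^K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $(V_x)_{x\ne0}$. Let $\mu$ be the spectral measure of $\delta_0$, and $\bar\mu$ its average over $V_0$. By spectral averaging, $\bar\mu$ is absolutely continuous \cite{SW}. Let $S$ be the set of energies at which $0$ carries a quasi-mode and $\sigma_0$ is $K$-thick for some $K$. This set does not depend on $V_0$. Each $E\in S$ lies in $\bigcup_K\mathcal R^K_0$ for all but one value of $V_0$.

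Almost surely $V_0$ is $K$-thick for some $K$, and $\mu$ does not charge the countable set of eigenvalues of $H^{(0)}$. At an atom of $\mu$ there is an eigenfunction with $\psi(0)=1$, and then $\psi=h_0$ and $\sigma_0=V_0$. So the point part of $\mu$ is almost surely carried by $S$.

In case (a), translation invariance gives $\bar\mu(S)>0$, and hence $|S|>0$, with positive probability. In case (b), $\bar\mu$ is carried by $S$. Its density is almost everywhere
\[
\lim_{\eta\downarrow0}\frac1\pi\Im\int\frac{\varrho(v)\,dv}{v-\sigma_0(E+i\eta)},
\]
which is positive if $\Re\sigma_0(E+i0)\in J$. Almost all such $E$ therefore lie in $S$.
\end{proof}

\subsection{Summability of the tunneling amplitudes}

By \eqref{eq:Gh}, the Green function at a regular site is square summable. The randomness of the potential improves this to summability.

\begin{lemma}\label{lem:count}
For every $E\in\R$ and $K\ge1$,
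\[
\sum_{y\ne0}\E\Big[\,|G(0,y;E)|\ \mathbf 1[E\in\mathcal R_0^K\cap\mathcal R_y^K]\,\Big]\le16K^6 .
\]
\end{lemma}

\begin{proof}
Let $B_y$ be the event that $y$ carries a quasi-mode, $\|h_y\|\le K$, $\sigma_y$ is $K$-thick, and the equation $(H^{(y)}-E)u^{(y)}=\delta_0$ has a solution of norm at most $2K^3$. This event does not depend on $V_y$.

It occurs whenever $0$ and $y$ are both $K$-regular. Indeed, $u=h_0/(V_0-\sigma_0)$ then solves $(H-E)u=\delta_0$ with $\|u\|\le K^2$, and one can take $u^{(y)}=u-u(y)h_y$.

Now fix a configuration in $B_y$ with $h_y(0)\ne0$, and vary $V_y$. Since $\langle\mathbf t_y,u^{(y)}\rangle=-\overline{h_y(0)}$, for $V_y\ne\sigma_y$ the unique solution of $(H-E)u=\delta_0$ is
\[
u=u^{(y)}+\frac{\overline{h_y(0)}}{V_y-\sigma_y}\,h_y .
\]
Put $\gamma=|h_y(0)|/K^2\le1/K$. With probability at least $\gamma/K$ we have $\gamma/2\le|V_y-\sigma_y|\le\gamma$. In that case $K^2\le|u(y)|\le2K^2$ and $\|u\|\le4K^3$.

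Let $C_y$ be the event that $(H-E)u=\delta_0$ has a unique solution, with $\|u\|\le4K^3$ and $|u(y)|\ge K^2$. We have shown that
\[
\PP(C_y)\ge K^{-3}\,\E\big[\,|h_y(0)|\,\mathbf 1_{B_y}\big].
\]
All the events $C_y$ refer to the same vector $u$, so at most $16K^2$ of them occur together. Sum over $y$, and use that $|G(0,y;E)|\le K|h_y(0)|$ when $y$ is $K$-regular.
\end{proof}

\section{The Green function at complex energies}

\subsection{Decay away from the real axis}

Off the real axis the Green function decays at least as fast as the hopping, and far from the axis the direct term dominates. The proof uses approximation by banded operators, as in \cite{GK}, and the Combes--Thomas argument \cite{CT}.

\begin{lemma}\label{lem:decay}
Assume the first bound in \eqref{eq:alpha}. Then for all $L\ge1$,
\begin{equation}\label{eq:upper}
\sum_{|y|\ge L}\E|G(0,y;z)|^2\le C(z)\,L^{d-2\alpha},
\end{equation}
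where $C(z)$ is locally bounded on $\C^+$. Moreover, for $\eta\ge1$,
\begin{equation}\label{eq:direct}
\sum_{|y|\ge L}\E\left|G(0,y;i\eta)+\frac{T(-y)}{(V_0-i\eta)(V_y-i\eta)}\right|^2\le C\eta^{-6}L^{d-2\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
For a bounded, translation covariant random operator $A$ put $\|A\|_2^2=\E\|A\delta_0\|^2$. Stationarity gives $\|A\|_2=\|A^*\|_2$. Hence $\|BAB'\|_2\le\|B\|\,\|A\|_2\,\|B'\|$, where $\|\cdot\|$ is the essential supremum of the operator norm. Let $s=\alpha-d/2$ and $\eta=\Im z$.

Choose a smooth even $\chi:\R^d\to[0,1]$ which equals one on the unit ball and vanishes outside the ball of radius two. Set $T_{-1}=0$, and $T_j(x)=\chi(2^{-j}x)T(x)$ for $j\ge0$. Put $G_j=(T_j+V-z)^{-1}$, so that $D:=G_{-1}$ is diagonal. For $a\in\C^d$ write $A^a(x,y)=e^{a\cdot(x-y)}A(x,y)$.

Multiplying a kernel by $e^{ik\cdot(x-y)}$ is a unitary conjugation. By Fourier inversion, multiplying it by $\varphi(2^{-j}(x-y))$ therefore increases the operator norm by a factor of at most $C\|\widehat\varphi\|_1$. For $|a|\le2^{-j}$ this and \eqref{eq:alpha} give
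\[
\|T_j^a\|\le C,\qquad\|T_j^a-T_j\|\le C2^j|a|,\qquad\|(T_j-T_{j-1})^a\|_2\le C2^{-js}.
\]
Let $|a|\le c_\eta2^{-j}$, where $c_\eta=c\min\{\eta,1\}$ and $c$ is small. Then $(T_j^a+V-z)^{-1}$ exists, is analytic in $a$, and has norm at most $2/\eta$. It equals $G_j^a$ for imaginary $a$, and hence for all these $a$. The same holds for $G_{j-1}^a$. Thus
\begin{equation}\label{eq:tele}
(G_j-G_{j-1})^a=-G_j^a\,(T_j-T_{j-1})^a\,G_{j-1}^a
\end{equation}
has $\|\cdot\|_2$-norm at most $C\eta^{-2}2^{-js}$. Taking real $a$ along the $2d$ coordinate directions, we obtain
\[
\Big(\sum_{|y|\ge L}\E|(G_j-G_{j-1})(0,y)|^2\Big)^{1/2}\le C\eta^{-2}\,2^{-js}\exp\big(-c_\eta2^{-j}L/\sqrt d\big).
\]
The sum of the right side over $j\ge0$ is at most $C\eta^{-2}(c_\eta L)^{-s}$. Since $\|G-G_j\|_2\le\eta^{-2}\|T-T_j\|_2\to0$, this proves \eqref{eq:upper}.

For $\eta\ge1$ we also have $\|G_j^a-D\|=\|G_j^aT_j^aD\|\le C\eta^{-2}$. Adding $D(T_j-T_{j-1})^aD$ to \eqref{eq:tele} thus leaves an operator of $\|\cdot\|_2$-norm at most $C\eta^{-3}2^{-js}$. The same summation gives \eqref{eq:direct}.
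\end{proof}

\subsection{Comparison with boundary values}

Let $f(z)=\int(t-z)^{-1}\mu(dt)$, where $\mu$ is a complex measure of total variation $\|\mu\|$. We use two classical facts \cite{Du}. The first is Kolmogorov's bound
\begin{equation}\label{eq:weak}
\big|\{E:|f(E+i0)|>u\}\big|\le C\|\mu\|/u .
\end{equation}
The second is that analytic functions on the disc with values in a half plane belong to the Hardy classes $H^s$, $s<1$. Since $f$ is a linear combination of Herglotz--Pick functions, it obeys
\begin{equation}\label{eq:PJ}
\log|f(z)|\le\int\log|f(E+i0)|\,\omega_z(dE),
\end{equation}
where $\omega_z$ is the harmonic measure of $\C^+$ at $z$.

We also note a consequence of the concavity of the logarithm. If $\omega$ is a probability measure, $\omega(S)\ge1-\varepsilon$, and $\int_S|f|\,d\omega\le A\le1$, then
\begin{equation}\label{eq:concave}
\int\log|f|\,d\omega\le(1-\varepsilon)\log A+1+\int\log^+|f|\,d\omega .
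\end{equation}

\section{The self-energy on finite graphs}\label{sec:local}

This section is needed only for Theorem~\ref{thm:band}. Here $H=T+V$ is an $M\times M$ matrix, and $T$ is real symmetric with eigenvalues $t_k$. The density $\varrho$ is fixed, and is positive and $C^2$ near a compact interval $I$. Statements are made for large $M$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\varrho$ and $I$.

\subsection{The effective medium}

On the part of $\C^+$ near $I$, the function $m(\sigma)=\int\varrho(v)(v-\sigma)^{-1}dv$ is Lipschitz, and $|m|\asymp\Im m\asymp1$. Hence there are $c_0>0$ and a compact set $\mathcal Z\subset\C^+$ such that
\begin{equation}\label{eq:Z}
-\Sigma-1/m(z+\Sigma)\in\mathcal Z
\end{equation}
whenever $\Re z\in I$, $0<\Im z\le c_0$, $|\Sigma|\le c_0$ and $\Im\Sigma\ge0$. Define the number of channels, the level width and the screened hopping amplitude by
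\[
r=\sum_k\min\{t_k^2,1\},\qquad\Gamma=\frac rM,\qquad
\tau=\max_{\zeta\in\mathcal Z}\max_{x\ne y}\big|(T-\zeta)^{-1}_{xy}\big| .
\]
We make three assumptions.
\begin{enumerate}
\item[(A1)] Every function of $T$ has constant diagonal. This holds if $T$ commutes with a transitive group of permutations.
\item[(A2)] At least a third of the $t_k$ are $\ge0$, and at least a third are $\le0$. This can be arranged by a shift of the energy.
\item[(A3)] $\Gamma\to0$, and $\Gamma^2/\tau^2\ge M^a$ for some fixed $a\in(0,1)$.
\end{enumerate}
The reference operator is given by the coherent potential approximation \cite{So}.

\begin{lemma}\label{lem:cpa}
Let $\Re z\in I$ and $0<\Im z\le\Gamma$. There are $w,\sigma\in\C$ with $z-w\in\mathcal Z$ such that
\[
g:=(T+w-z)^{-1}_{xx}=\frac1{w-\sigma}=m(\sigma).
\]
They satisfy $\kappa:=-\Im w\asymp1$, $|\sigma-z|\lesssim\sqrt\Gamma$ and $\Im\sigma\asymp\Gamma$. Moreover $\tau^2\gtrsim\Gamma/M$.
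\end{lemma}

\begin{proof}
For $\zeta\in\mathcal Z$, let $m_T(\zeta)$ and $v(\zeta)$ be the mean and the variance of $(t_k-\zeta)^{-1}$ for uniformly distributed $k$. Since $|(t_k-\zeta)^{-1}+\zeta^{-1}|\lesssim\min\{|t_k|,1\}$, we have $|m_T+\zeta^{-1}|\lesssim\sqrt\Gamma$ and $v\lesssim\Gamma$. For each $k$ there are at least $M/4$ indices $l$ with $|t_l|\le1$ and $t_kt_l\le0$. Therefore
\[
v(\zeta)=\frac1{2M^2}\sum_{k,l}\frac{|t_k-t_l|^2}{|t_k-\zeta|^2|t_l-\zeta|^2}\gtrsim\Gamma .
\]
By (A1), $v(\zeta)=\sum_{y\ne x}|(T-\zeta)^{-1}_{xy}|^2\le M\tau^2$, which proves the last claim.

The function $S(\zeta)=-\zeta-1/m_T(\zeta)$ is $O(\sqrt\Gamma)$, and $\Im S=v\,\Im\zeta/|m_T|^2\asymp\Gamma$. Composing $S$ with \eqref{eq:Z} gives a continuous map of the half disc $\{|\Sigma|\le c_0,\ \Im\Sigma\ge0\}$ into itself. Let $\Sigma$ be a fixed point, and put $\sigma=z+\Sigma$ and $w=\sigma+1/m(\sigma)$.
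\end{proof}

As before, define $\sigma_x(z)$ by $(H-z)^{-1}_{xx}=(V_x-\sigma_x(z))^{-1}$.

\begin{theorem}[Local law]\label{thm:local}
Assume \textup{(A1)--(A3)}. Fix $\varepsilon\in(0,a)$ and $\nu>0$. Let $\Re z\in I$ and $\Im z=\eta:=M^\varepsilon\tau^2/\Gamma$. Then, for large $M$ and uniformly in $\Re z$,
\[
\PP\Big(\max_x|\sigma_x(z)-\sigma|>M^{-\varepsilon/5}\,\Gamma\Big)\le M^{-\nu}.
\]
\end{theorem}

Note that $\eta/\Gamma\le M^{\varepsilon-a}\to0$. If $\tau^2\asymp\Gamma/M$, then $\eta\asymp M^{\varepsilon-1}$ is almost the level spacing. The proof takes up the rest of this section.

\subsection{Closing the sites one at a time}

Call a site \emph{open} if its potential is $w$, and \emph{closed} if it is $V_x$. Fix a site $o$, which stays open. Every other site starts open and is closed at an independent exponential time of rate one. Its value $V_x$ is revealed at that time.

Let $A$ be the current set of open sites, and $G$ the current resolvent at $z$. It is a symmetric matrix. For $x\in A$ write $G_{xx}=(w-\sigma_x)^{-1}$. The number $\sigma_x$ does not depend on the potential at $x$. Thus $\sigma_o$ starts at $\sigma$ and ends at $\sigma_o(z)$.

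Put $\theta=\kappa/(|g|^2\Im\sigma)\asymp1/\Gamma$. For $x,y\in A$ define
\[
F_{xy}=\sqrt\theta\,G_{xy}\mathbf 1[x\ne y],\quad Q_{xy}=|F_{xy}|^2,\quad
N_{xy}=\frac{\theta\eta}\kappa(G^*G)_{xy},\quad e_x=N_{xx}.
\]
Products of $F$, $Q$ and $N$ are taken over $A$. The Ward identity $\Im G=G^*(\eta+\kappa\mathbf 1_A)G$ gives
\begin{equation}\label{eq:ward}
\|\mathbf 1_AG\mathbf 1_A\|\le\frac1\kappa,\qquad0\le N\le\frac\theta{\kappa^2},\qquad
\sum_yQ_{xy}+e_x=\frac{|G_{xx}|^2\Im\sigma_x}{|g|^2\Im\sigma}.
\end{equation}
One may think of $Q_{xy}$ as the probability that a particle injected at $x$ is absorbed at $y$, and of $e_x$ as the probability that it is absorbed by $\eta$. The entries of $Q$ grow like $e^t$ as open sites disappear, until $e_x$ is of order one.

To make this precise, set
\[
t_{\max}=(\nu+3)\log M,\qquad\delta=\frac\varepsilon{5(\nu+3)},\qquad\ell=M^{\varepsilon/10}.
\]
At time zero, $e_x\asymp\eta/\Gamma$ does not depend on $x$. Let $\hat e$ solve
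\[
\hat e'=(1-\delta)\,\hat e\,(1-2\hat e),\qquad\hat e(0)=e_x(0)/2,
\]
and let $t_*$ be the time at which $\hat e=2/5$. Then $\hat e(t)\ge\frac15\hat e(0)e^{(1-\delta)\min\{t,t_*\}}$. Put
\[
q(t)=\theta\tau^2e^{\min\{t,t_*\}+\delta t},\qquad b=\ell q,\qquad\beta=b/\Gamma .
\]
For $t\le t_{\max}$ these choices give
\begin{equation}\label{eq:small}
b\le\beta\le\beta/\hat e\lesssim\ell M^{-\varepsilon}e^{2\delta t_{\max}}=M^{-\varepsilon/2}.
\end{equation}
Call the state at time $t\le t_{\max}$ \emph{admissible} if for all $x,y\in A$,
\begin{equation}\label{eq:adm}
\theta|G_{xy}-g\delta_{xy}|^2<b,\quad(Q^2)_{xx}<\sqrt\ell\,q,\quad(Q^3)_{xy}<2q,\quad e_x>\hat e .
\end{equation}
In an admissible state $|\sigma_x-\sigma|\lesssim\Gamma\sqrt\beta$ for all $x\in A$. With \eqref{eq:ward} this yields
\begin{equation}\label{eq:basic}
Q_{xy}\le b,\qquad\|F\|^2\lesssim1/\Gamma,\qquad\sum_yQ_{xy}=1-e_x+O(\sqrt\beta).
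\end{equation}
In particular $e_x$ and the row sums of $Q$ are at most $2$.

\subsection{Relevant estimates}

Fix an admissible state and close a site $v\in A$. Primes refer to the new state, and $\E$ is the average over $V_v$ alone. The rank-one formula reads
\begin{equation}\label{eq:update}
G'_{xy}=G_{xy}+\sqrt\theta\,\xi\,G_{xv}G_{vy},\qquad
\xi=\xi_v=\frac{(V_v-\sigma_v)^{-1}-G_{vv}}{\sqrt\theta\,G_{vv}^2}.
\end{equation}

\begin{lemma}\label{lem:xi}
We have $|\xi|^2\lesssim1/\Gamma$, $\ |\E\xi|\lesssim\Gamma\sqrt b$, and $\E|\xi|^2=1+O(\sqrt\beta)$.
\end{lemma}

\begin{proof}
The first bound follows from $\Im\sigma_v\asymp\Gamma$. For the second, both $m(\sigma_v)$ and $G_{vv}$ differ from $g$ by $O(\sqrt{\Gamma b})$. Finally,
\begin{align*}
\E\big|(V_v-\sigma_v)^{-1}-G_{vv}\big|^2
&=\frac{\Im m(\sigma_v)}{\Im\sigma_v}-2\Re\big(\overline{G_{vv}}\,m(\sigma_v)\big)+|G_{vv}|^2\\
&=\frac{\Im g}{\Im\sigma}-|g|^2+O(\sqrt\beta/\Gamma).
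\end{align*}
Since $\Im g=|g|^2(\kappa+\Im\sigma)$, the main term equals $\theta|g|^4$.
\end{proof}

Define symmetric matrices on $A$, which depend on $v$ and $V_v$, by
\[
X_{xy}=2\Re\big(\xi\,\overline{F_{xy}}F_{xv}F_{vy}\big),\qquad
Y_{xy}=|\xi|^2Q_{xv}Q_{vy}\mathbf 1[x\ne y].
\]
Both vanish on the row and column of $v$. Entrywise,
\begin{equation}\label{eq:XY}
|X|\le2\sqrt{QY},\qquad\sum_v\E Y\le(1+C\sqrt\beta)\,Q^2 ,
\end{equation}
where $QY$ under the root is the entrywise product. The matrix $Q'$ is obtained from $\widetilde Q=Q+X+Y$ by deleting the row and column of $v$.

A \emph{word} is a matrix product of two or three factors chosen from $Q,X,Y$. Its \emph{degree} is the number of letters $X$ plus twice the number of letters $Y$.

\begin{lemma}\label{lem:words}
For every word $W$ of degree $k\ge1$ and all $x,y\in A$,
\[
|W_{xy}|\lesssim\sqrt\beta\,b,\qquad\sum_v\E W_{xy}^2\lesssim\beta b^2 .
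\]
If $k\ne2$, or if $W$ consists of two letters $X$ and one letter $Q$, then also
\[
\sum_v|\E W_{xy}|\lesssim\sqrt\beta\,b .
\]
\end{lemma}

\begin{proof}
\emph{1. Bounds without cancellation.} The matrix $Q$ has entries at most $b$ and row sums $O(1)$. The matrix $Y$ has entries $O(\beta b)$ and row sums $O(\beta)$. So a word with $j$ letters $Y$ and no letter $X$ has entries $O(\beta^jb)$. If $j\ge1$, it also satisfies $\sum_v\E W_{xy}\lesssim\beta^{j-1}b$. To see this, bound uniformly the entries of the product to the right of the first $Y$, if there is one, and apply \eqref{eq:XY} to that $Y$.

For a general word, \eqref{eq:XY} and the Cauchy--Schwarz inequality give $|W_{xy}|\le8(W'_{xy}W''_{xy})^{1/2}$. Here $W'$ and $W''$ contain no $X$, and have $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ letters $Y$. Hence
\[
|W_{xy}|\lesssim\beta^{k/2}b,\qquad\text{and for }k\ge2:\quad\sum_v\E|W_{xy}|\lesssim\beta^{k/2-1}b .
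\]
It remains to bound the two sums for $k=1$, and the mean for the words $XXQ$, $XQX$ and $QXX$.

\emph{2. The cancellation.} Let $h$ be a real vector which does not depend on $v$. Then $(Xh)_u=2\Re(\xi F_{uv}\varphi_v)$, where $\varphi_v=\sum_yF_{vy}\overline{F_{uy}}h_y$. By \eqref{eq:basic}, $\sum_v|\varphi_v|^2\lesssim\|h\|_\infty^2/\Gamma$. With Lemma~\ref{lem:xi} this gives
\begin{equation}\label{eq:key}
\sum_v\E(Xh)_u^2\lesssim\beta\|h\|_\infty^2,\qquad\sum_v|\E(Xh)_u|\lesssim\sqrt\beta\,\|h\|_\infty .
\end{equation}
Up to transposition, an entry of a word of degree one has the form $\sum_up_u(Xh)_u$. Here $p$ and $h$ do not depend on $v$, $\|p\|_1\lesssim1$ and $\|h\|_\infty\lesssim b$. This settles $k=1$.

Up to transposition, an entry of each of the three remaining words has the form $\sum_uX_{xu}Z_u$. Here each $Z_u$ is an entry of $XQ$, so $\sum_v\E Z_u^2\lesssim\beta b^2$ by \eqref{eq:key}. Therefore
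\[
\sum_v\E\Big|\sum_uX_{xu}Z_u\Big|\le2\Big(\sum_{u,v}\E Y_{xu}\Big)^{1/2}\Big(\sum_uQ_{xu}\sum_v\E Z_u^2\Big)^{1/2}\lesssim\sqrt\beta\,b .\qedhere
\]
\end{proof}

From now on, for a quantity indexed by $x$ and $y$, sums over $v$ run over $A\setminus\{o,x,y\}$.

\begin{lemma}\label{lem:powers}
The increments of $(Q^2)_{xx}$ and of $(Q^3)_{xy}$ are bounded above by random variables $\Delta_v$ with $|\Delta_v|\lesssim\sqrt\beta\,b$ and $\sum_v\E\Delta_v^2\lesssim\beta b^2$. Their means satisfy
\[
\sum_v\E\Delta_v\le C\sqrt\beta\,b+
\begin{cases}6(Q^3)_{xx}&\text{for }(Q^2)_{xx},\\ 3(Q^4)_{xy}-2(Q^3)_{xy}&\text{for }(Q^3)_{xy}.\end{cases}
\]
\end{lemma}

\begin{proof}
For the square take $\Delta_v=(\widetilde Q^2-Q^2)_{xx}$ and expand it into words. By \eqref{eq:XY}, those of degree two add up to at most $6\sum_yQ_{xy}Y_{yx}$. The claim follows from \eqref{eq:XY} and Lemma~\ref{lem:words}.

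For the cube the increment is $(\widetilde Q^3-Q^3)_{xy}-D_v$, where $D_v$ is the $\widetilde Q$-weight of the three-step paths from $x$ to $y$ through $v$. The words $YQQ$, $QYQ$ and $QQY$ contribute at most $3(Q^4)_{xy}+C\sqrt\beta\,b$ to the mean. The other words are covered by Lemma~\ref{lem:words}. Since $\widetilde Q=Q+O(\sqrt\beta\,b)$ entrywise,
\[
D_v=Q_{xv}(Q^2)_{vy}+(Q^2)_{xv}Q_{vy}+O(\sqrt\beta\,b)\,(Q_{xv}+Q_{vy}).
\]
Thus $0\le D_v\lesssim b^2$. Omitting $v\in\{o,x,y\}$ changes the sum of the right side by $O(b^2)$. Hence $\sum_vD_v=2(Q^3)_{xy}+O(\sqrt\beta\,b)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

We apply the barrier estimate, Lemma~\ref{lem:barrier}, with $J=M^{-\varepsilon/50}$ to four families of processes $U$. Each is frozen once one of its indices is closed. For each we specify an interval $[u,u']$ on which the drift $\partial_tU+\sum_v\E\Delta_v$ is negative. Initially $Q_{xy}\le q(0)$, $G_{xx}=g$, and the row sums of $Q$ are at most one. So $U(0)\le u$ in every case.

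\emph{1. The entries.} Let $U$ be $\pm$ the real or imaginary part of $\sqrt{\theta/b}\,(G_{xy}-g\delta_{xy})$, with the interval $[\frac14,\frac12]$. By \eqref{eq:update} its jumps are the corresponding parts of $\xi F_{xv}F_{vy}/\sqrt b=O(\sqrt\beta)$. Their second moments add up to at most $C(Q^2)_{xy}/b\lesssim\ell^{-1/2}$. The drift is at most $-\delta U/2+C\Gamma<0$.

\emph{2. The square.} Let $U=(Q^2)_{xx}/(\sqrt\ell\,q)$, with the interval $[\frac12,1]$. Here and in the next step the jump bounds follow from Lemma~\ref{lem:powers}, since $\ell\sqrt\beta\lesssim M^{-3\varepsilon/20}$. The drift is at most $-\delta U+12\ell^{-1/2}+o(1)<0$.

\emph{3. The cube.} Let $U=(Q^3)_{xy}/q$, with the interval $[2-\frac\delta2,2]$. By \eqref{eq:adm} and \eqref{eq:basic},
\[
(Q^4)_{xy}=\sum_uQ_{xu}(Q^3)_{uy}\le2q\,(1-\hat e+o(1)).
\]
This is the maximum principle which closes the estimates. The drift is at most
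\[
6(1-\hat e)-(2+q'/q)\,U+o(1).
\]
For $t<t_*$ this is at most $6-(3+\delta)(2-\frac\delta2)+o(1)<0$. For $t>t_*$ it is at most $\frac{18}5-(4-\delta)+o(1)<0$.

\emph{4. The absorption by $\eta$.} Let $U=-e_x/\hat e$, with the interval $[-1-\frac\delta2,-1]$. By \eqref{eq:update},
\[
e_x'=e_x+2\Re(\xi F_{xv}N_{xv})+|\xi|^2Q_{xv}e_v,\qquad\sqrt{e_x'}\ge\sqrt{e_x}-C\sqrt\beta .
\]
The inequality and \eqref{eq:small} give condition (i) of Lemma~\ref{lem:barrier}. Since $e_v>\hat e$, the increment of $U$ is at most
\[
\Delta_v=-2\Re(\xi F_{xv}N_{xv})/\hat e-|\xi|^2Q_{xv}.
\]
By \eqref{eq:ward}, $|N_{xv}|^2\le2e_x$ and $\sum_v|N_{xv}|^2\lesssim e_x/\Gamma$. On the interval, Lemma~\ref{lem:xi} therefore gives
\[
|\Delta_v|\lesssim\sqrt{\beta/\hat e},\qquad\sum_v\E\Delta_v^2\lesssim\beta/\hat e,\qquad\sum_v\E\Delta_v=e_x-1+o(1).
\]
The drift is at most $(1-\frac\delta2)(1-2\hat e)+(1+\frac\delta2)\hat e-1+o(1)\le-\frac\delta2+o(1)$.

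There are $O(M^2)$ processes. Outside an event whose probability is smaller than any power of $1/M$, none of them reaches its level $u'$ up to and including the first time at which \eqref{eq:adm} fails. But \eqref{eq:adm} holds whenever all of them are below these levels. So the state is admissible up to $t_{\max}$.

By that time all sites other than $o$ are closed, except with probability $M^{-\nu-2}$. Hence $|\sigma_o(z)-\sigma|\lesssim\Gamma\sqrt\beta\lesssim\Gamma M^{-\varepsilon/4}$. A union bound over $o$ completes the proof. \qed

\section{The main results}

\subsection{Absence of eigenvalues for power-law hopping}

\begin{theorem}[Delocalization at every disorder]\label{thm:power}
Let $T$ be a bounded self-adjoint convolution operator on $\ell^2(\Z^d)$ with decay exponent $\alpha\in(d/2,d)$, in the sense of \eqref{eq:alpha}. Let the $V_x$ be iid with any absolutely continuous distribution. Then almost surely $T+V$ has no eigenvalues.
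\end{theorem}

Two examples show that the hypotheses are met by explicit kernels.
\begin{enumerate}
\item For $d\ge2$ take the dispersion relation $(k_F^2-|k|^2)_+^{\gamma}$, with $0<k_F<\pi$ and $0\le\gamma<(d-1)/2$. The kernel behaves like $\cos(k_F|x|-\phi)\,|x|^{-\alpha}$ with $\alpha=\gamma+(d+1)/2$. The case $\gamma=0$ is the projection onto a Fermi sea.
\item For $d=1$ take $T(x)=e^{ix\log|x|}|x|^{-\alpha}$ for $x\ne0$, with $\frac12<\alpha<1$. This operator is bounded by a theorem of Hardy and Littlewood \cite[Ch.~V, \S4]{Zy}.
\end{enumerate}

\begin{proof}
Suppose that eigenvalues occur with positive probability. We shall construct an analytic function on a connected domain which vanishes on a disc but not identically. Take $K$ from Lemma~\ref{lem:SW}(a), write $\mathcal R_y=\mathcal R_y^K$, and fix $\varepsilon>0$ with $(1-2\varepsilon)d>\alpha$.

\emph{1. A disc from which most energies are regular.} For every $V$, we have $\omega_{E+i\eta}(\mathcal R_0)\to1$ as $\eta\downarrow0$ at almost every $E\in\mathcal R_0$. By Fubini's theorem there is a non-random $z_0\in\C^+$ for which the events
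\[
\mathcal A_y=\{\omega_{z_0}(\R\setminus\mathcal R_y)\le\varepsilon/3\}
\]
have probability $p>0$. They are translates of one event, and product measures are mixing. So $\PP(\mathcal A_0\cap\mathcal A_y)\to p^2$ as $|y|\to\infty$. Let $\mathcal D$ be the disc of radius $\frac12\Im z_0$ about $z_0$. By Harnack's inequality, $\omega_z\le3\omega_{z_0}$ for $z\in\mathcal D$.

\emph{2. A random distant site.} By \eqref{eq:alpha} and the Cauchy--Schwarz inequality, there are $c>0$ and a sequence $L\to\infty$ along which
\[
\Lambda_L=\{y:\ L\le|y|\le2L,\ |T(-y)|\ge cL^{-\alpha}\}
\]
has at least $cL^d$ elements. Choose $y$ uniformly in $\Lambda_L$, independently of $V$, and put $f(z)=G(0,y;z)$. We claim that, with constants independent of $L$, each of the following fails with probability at most $p^2/4$:
\begin{equation}\label{eq:three}
|f(i\eta_1)|\ge c_1L^{-\alpha},\qquad\sup_\Omega|f|\le C_1L^{-\alpha},\qquad
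\int_{\mathcal R_0\cap\mathcal R_y}|f|\,d\omega_{z_0}\le C_1L^{-d}.
\end{equation}
Here $\eta_1$ is large, and $\Omega$ is a connected open set with compact closure in $\C^+$ which contains $\mathcal D$ and $i\eta_1$.

For the first bound, suppose that $|V_0|,|V_y|\le\eta_1$. The direct term in \eqref{eq:direct} then has modulus at least $cL^{-\alpha}/(2\eta_1^2)$. The remainder has mean square at most $C\eta_1^{-6}L^{-2\alpha}$. With $c_1=c/(4\eta_1^2)$, the probability of failure is thus at most $C\eta_1^{-2}+2\PP(|V_0|>\eta_1)$, and we fix $\eta_1$ accordingly. The second bound follows from \eqref{eq:upper}, the subharmonicity of $|f|^2$, and Markov's inequality. The third follows from Lemma~\ref{lem:count} and Markov's inequality.

\emph{3. The contradiction.} For each large $L$ in the sequence, pick a pair $(V,y)$ for which $\mathcal A_0\cap\mathcal A_y$ and \eqref{eq:three} hold, and call the resulting function $f_L$. For $z\in\mathcal D$ the set $\mathcal R_0\cap\mathcal R_y$ has $\omega_z$-measure at least $1-2\varepsilon$. Also $\int\log^+|f_L|\,d\omega_z\le C$ by \eqref{eq:weak}. Hence \eqref{eq:PJ} and \eqref{eq:concave} give
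\[
\sup_{\mathcal D}L^\alpha|f_L|\le CL^{\alpha-(1-2\varepsilon)d}\longrightarrow0 .
\]
By Montel's theorem, a subsequence of $L^\alpha f_L$ converges to an analytic function on $\Omega$. The limit vanishes on $\mathcal D$ and has modulus at least $c_1$ at $i\eta_1$, which is impossible.
\end{proof}

\subsection{Arbitrary hopping}

The next result makes no assumption on the form of the kernel, which may for instance be lacunary or strongly anisotropic.

\begin{theorem}[Converse of localization at strong disorder]\label{thm:converse}
There is an absolute constant $C_*$ with the following property. Let $T$ be a bounded self-adjoint convolution operator on $\ell^2(\Z^d)$ with
\[
\sum_x|T(x)|^p=\infty\qquad\text{for some }p\in(1,2).
\]
Let $\varrho$ be supported in $[-\lambda,\lambda]$ and bounded below there by a positive constant. If $\lambda\ge C_*\|T\|/(p-1)^2$, then almost surely $T+V$ has non-empty continuous spectrum.
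\end{theorem}

\begin{proof}
Otherwise, by ergodicity, the spectrum is almost surely pure point. It lies in $[-R,R]$, where $R=\lambda+\|T\|$. The map $z(\zeta)=\frac R2(\zeta+\zeta^{-1})$ sends the unit disc onto the complement of this interval in the Riemann sphere. For $y\ne0$ put
\[
f_y(\zeta)=G(0,y;z(\zeta))=-4R^{-2}\,T(-y)\,\zeta^2+O(\zeta^3).
\]
For real $\phi$ we have
\[
\frac1{R\cos\phi-z(\zeta)}=-\frac{2\zeta}{R(1-\zeta^2)}\cdot\frac{1-\zeta^2}{1-2\zeta\cos\phi+\zeta^2},
\]
and the last factor has positive real part. By the spectral theorem, $f_y$ therefore belongs to $H^s$ for $s<1/2$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log\frac{4|T(-y)|}{R^2}\le\int\log|f_y(e^{i\phi})|\,d\omega ,
\end{equation}
where $\omega$ is the product of $\PP$ and the uniform distribution of $\phi$.

The energy $E=R\cos\phi$ falls in a set $B$ with probability at most $C(|B|/R)^{1/2}$. With \eqref{eq:weak}, this shows that $\int\log^+|f_y|\,d\omega$ is bounded uniformly in $y$.

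Next apply \eqref{eq:weak} to $\langle\mathbf t_0,(H^{(0)}-z)^{-1}\mathbf t_0\rangle$. Outside a set of energies of measure $C\|T\|$ it gives $|\sigma_0(E+i0)-E|\le2\|T\|$. So $|\Re\sigma_0(E+i0)|<\lambda$ on $[-R,R]$, apart from a set of measure $C\|T\|$. By Lemma~\ref{lem:SW}(b), for large $K$,
\[
\omega(E\notin\mathcal R_0^K)\le\varepsilon:=C'\sqrt{\|T\|/\lambda},
\]
with an absolute constant $C'$. Choose $C_*$ so that $\varepsilon\le(p-1)/4$. Then $p(1-2\varepsilon)\ge1$.

The event $S_y=\{E\in\mathcal R_0^K\cap\mathcal R_y^K\}$ has measure at least $1-2\varepsilon$. On it, the boundary values of $G(0,y;\cdot)$ from both half planes are given by \eqref{eq:Gh}. By Lemma~\ref{lem:count}, the numbers $A_y=\int_{S_y}|f_y|\,d\omega$ are summable. From \eqref{eq:jensen} and \eqref{eq:concave} we get $|T(-y)|\le CA_y^{1-2\varepsilon}$ for all but finitely many $y$. Hence $\sum_y|T(y)|^p<\infty$, a contradiction.
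\end{proof}

\subsection{Bands of $\ell^2$-delocalized states}

We return to the setting of Section~\ref{sec:local}. By Lemma~\ref{lem:cpa} one always has $\tau^2\gtrsim\Gamma/M$. Call $T$ \emph{flat} if $\tau^2\le M^{o(1)}\Gamma/M$.

\begin{theorem}[Size of the hybridized states]\label{thm:band}
Assume \textup{(A1)--(A3)}, and fix $\varepsilon\in(0,a)$ and $\nu>0$. For large $M$, with probability at least $1-M^{-\nu}$, every normalized eigenvector $\psi$ of $T+V$ with eigenvalue $E\in I$ satisfies
\begin{equation}\label{eq:lorentz}
|\psi(x)|^2\le\frac{M^\varepsilon\,\tau^2}{(V_x-E^*)^2+\Gamma^2}\qquad\text{for all }x .
\end{equation}
Here $E^*=E+O(\sqrt\Gamma)$ is a non-random function of $E$. If $T$ is flat, then moreover:
\begin{enumerate}
\item $\|\psi\|_\infty^2\le M^{2\varepsilon}/r$;
\item all but $M^{-\varepsilon}$ of the $\ell^2$ mass of $\psi$ lies on a set of at most $M^{4\varepsilon}r$ sites.
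\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta=M^{\varepsilon/2}\tau^2/\Gamma$. Then $\eta\ge1/M$, so $I$ has an $\eta$-net with $O(M)$ points. Apply Theorem~\ref{thm:local} at each of them, with $\varepsilon/2$ and $\nu+2$. Given $E$, let $z$ lie above the nearest point of the net, and put $E^*=\Re\sigma$. Then
\[
|\psi(x)|^2\le2\eta\,\Im\frac1{V_x-\sigma_x(z)}\lesssim\frac{\eta\,\Gamma}{(V_x-E^*)^2+\Gamma^2}.
\]
This proves \eqref{eq:lorentz}, and (1) follows.

Since $M\Gamma=r\gtrsim M^a$, Chernoff's bound shows the following, except with probability smaller than any power of $1/M$. For every value of $E^*$ and every $u=2^k\Gamma$, $k\ge0$, at most $CMu$ sites satisfy $|V_x-E^*|\le u$. Thus at most $M^{4\varepsilon}r$ sites have $|V_x-E^*|\le M^{3\varepsilon}\Gamma$. Summing \eqref{eq:lorentz} over dyadic ranges of $|V_x-E^*|$, we find that the other sites carry a mass of at most $CM^{1-2\varepsilon}\tau^2/\Gamma\le M^{-\varepsilon}$.
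\end{proof}

For flat $T$ the eigenvectors thus have fractal dimension $\log r/\log M+o(1)$. Here are two explicit families.

\emph{Projections.} Let $T=-\Pi$, where $\Pi$ is a real orthogonal projection of rank $r$ with constant diagonal. Off the diagonal, $(T-\zeta)^{-1}$ is a multiple of $\Pi$. So $T$ is flat if $|\Pi_{xy}|\le C\sqrt r/M$ for $x\ne y$. On $\mathbb F_p^n$, with $n\ge2$ fixed and $p$ a large prime, project onto the frequencies $(k,k^3,\dots,k^{2n-1})$, $k\in\mathbb F_p$. Weil's bound on exponential sums gives flatness, and the dimension is $1/n$.

\emph{Paley graphs.} Let $T$ be $M^{-\gamma/2}$ times the adjacency matrix of a Paley graph, with $1<\gamma<2$. The adjacency eigenvalues are $(M-1)/2$ and $(-1\pm\sqrt M)/2$. The off-diagonal entries of the corresponding projections are $1/M$ and $O(M^{-1/2})$. Hence $\tau\asymp M^{-\gamma/2}$ and $r\asymp M^{2-\gamma}$. The dimension is $2-\gamma$, as in the Rosenzweig--Porter model.

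\section{Discussion}

\subsection{Relation with the hybridization criterion}

The rule proposed in \cite{ASW} compares the tunneling amplitude $\tau$ with the level spacing $\Delta$. On the lattice, at distance $L$, their ratio is $L^{d-\alpha}$. Theorem~\ref{thm:power} shows that the divergence of this ratio excludes all eigenvalues. It also shows that for bounded hopping the ratio may be computed from the bare kernel.

On a finite graph with flat hopping, $\tau/\Delta\approx M\tau\approx\sqrt r$. By Theorem~\ref{thm:band} an eigenvector then occupies $(\tau/\Delta)^2$ sites, as Fermi's golden rule predicts. For a projection of rank one the screened amplitude is $O(1/M)$ however strong the coupling is. The ratio then stays bounded, which accounts for the partial character of the delocalization on the complete graph.

\subsection{What remains open}

The comparison of real and complex energies loses an arbitrarily small power. For this reason the proofs do not reach $\alpha=d$ or $p=1$. Theorem~\ref{thm:converse} gives continuous spectrum, but does not exclude eigenvalues at other energies. Neither lattice theorem decides whether the continuous spectrum is absolutely continuous. On finite graphs we have not determined the local eigenvalue statistics, which should pass from the \v Seba process of \cite{ASW} to those of the Gaussian orthogonal ensemble as $r$ grows.

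\appendix

\section{A barrier estimate}

\begin{lemma}\label{lem:barrier}
Let $U$ be a real function of time and of the state of the process in Section~\ref{sec:local}. Assume that for each state it is continuous and piecewise $C^1$ in time. Let $u<u'$ be constants with $U(0)\le u$, and let $J=M^{-c}$ with $c>0$. Suppose that in every admissible state:
\begin{enumerate}
\item[(i)] if $U\le u$, then $U\le u+J$ after any closing;
\item[(ii)] if $u\le U\le u'$, then closing $v$ increases $U$ by at most a random variable $\Delta_v$, where
\[
|\Delta_v|\le J,\qquad\sum_v\E\Delta_v^2\le J^2,\qquad\partial_tU+\sum_v\E\Delta_v\le0 .
\]
\end{enumerate}
Stop the process at $t_{\max}$ or at the first inadmissible time, whichever is earlier. Then, except with probability smaller than any power of $1/M$, we have $U<u'$ up to and including the stopping time.
\end{lemma}

\begin{proof}
Add up the variables $\Delta_v$ over the closings made from a state with $U\in[u,u']$, up to the stopping time, and subtract the compensator. This gives a martingale $\mathcal M$ with jumps at most $J$ and predictable quadratic variation at most $J^2t_{\max}$. Freedman's inequality in continuous time \cite[Lemma~2.1]{vdG} states that
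\[
\PP\big(\sup|\mathcal M|\ge h\big)\le2\exp\Big(-\frac{h^2}{2(J^2t_{\max}+Jh)}\Big).
\]
Take $h=J\log^2M$. Suppose that $U$ first reaches $[u',\infty)$ at a time $t$ not later than the stopping time. Let $s=\sup\{s'<t:U(s')\le u\}$. By (i), $U(s)\le u+J$. By (ii), $U(t)-U(s)\le\mathcal M(t)-\mathcal M(s)$. If $\sup|\mathcal M|<h$, this gives $U(t)\le u+J+2h<u'$, a contradiction.
\end{proof}

\end{document}
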